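\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbf W}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\dash}{\noindent--\ }
\title{On doubly transitive codes over the binary symmetric channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is an absolute constant $R_0>0$ such that all doubly transitive binary linear codes of rate $0<R\le R_0$, and in particular extended BCH codes, achieve capacity under bit-MAP decoding on the binary symmetric channel, and hence on every binary memoryless symmetric channel. No nesting property is assumed. Equivalently, noise increases the Shannon entropy of such a code as fast as its rate allows. This was known for R\'enyi entropies of order $q\ge2$.

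The proof reveals a random subset of the coordinates, as an erasure channel does, and deduces that the decoding function has a Gaussian limit all of whose translates are again legitimate estimators. Rates above $R_0$ remain open.
\end{abstract}

\section{Introduction}

We study the performance of highly symmetric binary linear codes on the binary symmetric channel (BSC) and on other binary memoryless symmetric (BMS) channels.

A code is \emph{doubly transitive} if its group of coordinate permutations acts transitively on ordered pairs of distinct coordinates. A family of codes has rate $R$ if its lengths $n$ tend to infinity and its rates tend to $R$. We write $h$ for the binary entropy function, and $T\sim\lambda$ for a random subset of $[n]$ containing each element independently with probability $\lambda$.

\begin{definition}
A family of rate $R$ \emph{achieves capacity under bit-MAP decoding} on a class of channels if, on every channel in the class with capacity greater than $R$, the average error probability of the optimal guess of a transmitted bit tends to $0$.
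\end{definition}

Kudekar et al.\ \cite{KKMPSU} proved that doubly transitive codes achieve capacity on the erasure channel, and left open whether this symmetry suffices on other BMS channels. Reed--Muller codes do achieve capacity on all of them, by Reeves and Pfister \cite{RP} for bit errors and by Abbe and Sandon \cite{AS} for block errors. These proofs, and their extension in \cite{PR}, need the code to have overlapping puncturings of nearly its own rate. BCH codes are not known to have this nesting property.

A second line of work studies noise by revealing a random set of coordinates. Samorodnitsky \cite{S20} bounded the logarithm of the $\ell_q$ norm of a noisy nonnegative function $f$ by $\E_{T\sim\lambda}\log\|\E(f|T)\|_q$, with the optimal $\lambda$, for integer $q\ge2$ (see \cite{AHO} for real $q\ge 2$). He deduced in \cite{S22} that noise increases the corresponding R\'enyi entropies of a doubly transitive code as fast as possible. Capacity on the BSC is the same statement for $q=1$, which the inequality does not reach. The decoding guarantee it gives for crossover probability $\epsilon$ (\cite{HSS}, see also \cite{KH}) requires $2\sqrt{\epsilon(1-\epsilon)}<2^{1-R}-1$. For small $R$ this asks for a capacity of about $2R$. We remove the loss at all sufficiently small rates.

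\begin{theorem}\label{thm:main}
There is an absolute constant $R_0>0$ such that every family of doubly transitive binary linear codes of rate $0<R\le R_0$ achieves capacity under bit-MAP decoding on the class of all BMS channels.
\end{theorem}

\begin{corollary}\label{cor:entropy}
Let $X$ be uniform on such a code and let $Y$ be its output on the BSC with crossover probability $0\le\epsilon\le\frac12$. Then $H(Y)=\min\{1,R+h(\epsilon)\}\cdot n+o(n)$.
\end{corollary}

We add three remarks.

\dash Extended primitive narrow-sense BCH codes are doubly transitive and exist at every rate \cite{KKMPSU}. As far as we know, they were not known to achieve the capacity of the BSC at any fixed rate $0<R<1$.

\dash The theorem gives the exact capacity at each rate $R\le R_0$, but it does not answer the whole question. We prove nothing for $R>R_0$ or for block errors, and we have not computed $R_0$.

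\dash Like the inequality of \cite{S20,S22}, our proof involves an exactly revealed set $T\sim\lambda$. We do not use the inequality itself.

\medskip
\emph{A zero-one law}

From now on the code $C$ is a subgroup of $\{\pm1\}^n$ under coordinatewise multiplication, and $X$ is uniform on $C$. The \emph{channel $(\theta,t)$} reveals a bit with probability $t$, and otherwise sends it through the BSC with crossover probability $(1-\theta)/2$. We write its output as $Y_j=X_jZ_j$, where the $Z_j$ are independent, equal to $1$ with probability $t$ and to $\pm\theta$ with probability $(1-t)(1\pm\theta)/2$. Put
\[
f_i(z)=\frac{\sum_{c\in C}c_i\prod_{j\ne i}(1+c_jz_j)}{\sum_{c\in C}\prod_{j\ne i}(1+c_jz_j)},
\qquad\text{so that}\qquad f_i(Z)=X_i\,\E[X_i\mid Y_{\sim i}].
\]
Here $Y_{\sim i}$ omits coordinate $i$. Given $|f_i(Z)|=u$, we have $f_i(Z)=\pm u$ with probability $(1\pm u)/2$. Hence $\E f_i=\E f_i^2$, and $\log(1+f_i)$ has uniformly bounded moments of every order.

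We fix a nonprincipal ultrafilter on the lengths, and take all limits in $n$ along it. Since it is arbitrary, the final conclusions hold as ordinary limits. Let $M(\theta,t)=\lim\E f_i$. This is nondecreasing in both arguments. Call $(\theta,t)$ \emph{regular} if $0<\theta\le\frac14$, $0<t\le\frac12$, and
\[
\kappa(\delta):=\big(M(\theta+\delta,t+\delta)-M(\theta,t)\big)^{1/2}\to0\qquad\text{as }\delta\downarrow0 .
\]

\begin{proposition}\label{pro:01}
There is an absolute constant $0<\theta_0\le\frac14$ such that, for every doubly transitive family and every regular $(\theta,t)$ with $\theta\le\theta_0$, we have $M(\theta,t)\in\{0,1\}$.
\end{proposition}

\emph{A Gaussian limit}

The zero-one law comes from three statements, each valid at every regular point. Let $x$ have the standard Gaussian law $\gamma$ on $\R^{\mathbb N}$. For $\Phi\in L^2(\gamma)$, let $\W_N(\Phi)$ be the squared norm of its part of Hermite degree $N$.

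\begin{proposition}\label{pro:limit}
The function $f_i(Z)$ is represented, in the sense of Section~\ref{sec:limit}, by a function $U:\R^{\mathbb N}\to[-1,1]$. For every finitely supported vector $v$ and every odd bounded Borel function $\phi$,
\begin{equation}\label{eq:translate}
\E\,\big(1-U(x)\big)\,\phi\big(U(x+v)\big)=0 .
\end{equation}
\end{proposition}

\begin{proposition}\label{pro:tree}
With $\psi_1(s)=\theta^{-1}\operatorname{artanh}(\theta s)$, we have $\sum_{N\ge1}(N-2)\,\W_N(\psi_1(U))\le0$.
\end{proposition}

\begin{proposition}\label{pro:linear}
$\W_1(U)\le A\theta^2$ for an absolute constant $A$.
\end{proposition}

Let us explain how these fit together.

\dash The Gaussian variables are limits of polynomials in the noise which do not factor. Decompositions of this kind are due to De and Servedio \cite{DS}; see also \cite{HMP,J}. The coupling behind \eqref{eq:translate} uses the replica symmetry of Nishimori \cite{N}. The function $f_i$ and its concentration are central in \cite{RP}.

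\dash Proposition~\ref{pro:tree} reflects the fact that the average degree in a tree is below $2$. It forces the linear part of $U$ to be about as large as its part of degree at least $3$.

\dash Proposition~\ref{pro:linear} comes from convexity. For small $\theta$ the two bounds leave $U$ close to a quadratic polynomial, and a bounded quadratic polynomial is constant. This is the only reason for the restriction on the rate.

Section~\ref{sec:main} derives Theorem~\ref{thm:main}, Corollary~\ref{cor:entropy} and Proposition~\ref{pro:01} from the last three propositions. These are proved in Sections~\ref{sec:limit}, \ref{sec:tree} and~\ref{sec:linear}. Three auxiliary lemmas are left to Section~\ref{sec:remaining}.

\section{Proofs of Theorem~\ref{thm:main}, Corollary~\ref{cor:entropy} and Proposition~\ref{pro:01}}\label{sec:main}

\subsection*{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:entropy}}

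Let $\capa(\theta)=1-h((1-\theta)/2)$ and $R_0=\capa(\theta_0/2)$. We first show that $H(X|Y)=o(n)$ on the channel $(\theta,0)$ whenever $\capa(\theta)>R$.

Choose $\theta'<\min\{\theta,\theta_0\}$ with $\capa(\theta')>R$. The function $s\mapsto M(\theta'+s,s)$ is monotone, so $(\theta'+s,s)$ is regular for arbitrarily small $s>0$. On this channel
\[
\log_2|C|\ \ge\ I(X;Y)\ \ge\ \sum_i\big(I(X_i;Y_i)-I(X_i;Y_{\sim i})\big)\ \ge\ n\big(\capa(\theta')-\E f_1^2\big),
\]
where we used $1-h((1-u)/2)\le u^2$. Thus $M\neq0$, and Proposition~\ref{pro:01} gives $M=1$. Therefore $H(X|Y)\le\sum_iH(X_i|Y_{\sim i})=o(n)$. Withholding the revealed bits costs at most $sn$ bits of entropy. So $H(X|Y)\le sn+o(n)$ on the channel $(\theta,0)$, and $s$ is arbitrarily small.

The corollary follows when $R+h(\epsilon)<1$, since $H(Y)=I(X;Y)+nh(\epsilon)$. For larger $\epsilon$ it follows because $H(Y)$ is at most $n$ and is nondecreasing in $\epsilon$.

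Now let $Y$ be the output of a BMS channel of capacity $I_0>R$. Obtain $Y'$ by erasing each $Y_i$ with a probability $\alpha>0$ such that $(1-\alpha)I_0>R$. For every input distribution on $\{\pm1\}^n$, a BMS channel conveys at least as much information as the BSC of the same capacity (\cite{GNSW} for $n=1$, and \cite{KM} for the passage to products). Hence $H(X|Y')=o(n)$. On the other hand,
\[
H(X|Y')\ \ge\ I(X;Y|Y')\ \ge\ \sum_iI(X_i;Y_i|Y_{\sim i},Y_i')\ =\ \alpha\sum_iI(X_i;Y_i|Y_{\sim i}).
\]
By concavity, an input of bias $p$ conveys at least $2I_0\min\{p,1-p\}$ bits. So the $i$-th summand is at least $2I_0$ times the error probability of guessing $X_i$ from $Y_{\sim i}$. The average bit error therefore tends to $0$. \qed

\subsection*{Proof of Proposition~\ref{pro:01}}

Let $V=\Var U=M(1-M)$. We use the following lemma, whose proof is in Section~\ref{sec:remaining}.

\begin{lemma}\label{lem:cubic}
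There are absolute constants $v_0,c_0>0$ such that $\W_1(U)+\W_2(U)\le V/9$ if $V\le v_0$, and $\W_{\ge3}(U)\ge c_0$ if $V\ge v_0$.
\end{lemma}

The function $\psi_1(s)-s$ is $2\theta^2$-Lipschitz, so $\Var(\psi_1(U)-U)\le4\theta^4V$. Proposition~\ref{pro:tree} gives $\W_{\ge3}(\psi_1(U))\le\W_1(\psi_1(U))$, and hence
\[
\sqrt{\W_{\ge3}(U)}\ \le\ \sqrt{\W_1(U)}+4\theta^2\sqrt V .
\]
If $0<V\le v_0$, this says $\sqrt{8/9}\le\frac13+\frac14$, which is false. If $V\ge v_0$, Proposition~\ref{pro:linear} turns it into $\sqrt{c_0}\le\sqrt A\,\theta+4\theta^2$, which is false for $\theta$ below an absolute constant. Thus $V=0$. \qed

\section{Proof of Proposition~\ref{pro:limit}}\label{sec:limit}

\subsection*{Gaussian representations}

Let $1,\chi_1,\chi_2$ be an orthonormal basis for the functions of $Z_j$, with $\chi_1(1)=0$. An \emph{index} is a pair $u=(j,a)\in[n]\times\{1,2\}$. We call $j$ its coordinate and put $\chi_u=\chi_a(Z_j)$. A tensor of order $k$ is a sequence, in $n$, of real arrays with $k$ \emph{positions}, each of which takes an index. We identify tensors at Euclidean distance $o(1)$.

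A tensor of bounded norm is \emph{admissible} if the entries with a repeated coordinate have norm $o(1)$, and the entries involving any one coordinate have norm $o(1)$, uniformly in that coordinate. Admissible tensors of order $k$ form a Hilbert space $\mathcal T_k$, a closed subspace of the ultraproduct. Splitting the positions into two nonempty sets turns a tensor into a matrix, called a \emph{flattening}. An admissible tensor is \emph{primitive} if all its flattenings have operator norm $o(1)$. Let $\mathcal P_k\subseteq\mathcal T_k$ be the subspace of primitive tensors; thus $\mathcal P_1=\mathcal T_1$.

For symmetric $b\in\mathcal T_k$ put $I(b)=(k!)^{-1/2}\sum b(u_1,\dots,u_k)\chi_{u_1}\cdots\chi_{u_k}$, summing over indices with distinct coordinates. This map is an isometry. We rely on two published results.

\textbf{(A)} \cite{MOO} Consider finitely many multilinear polynomials of bounded degree and norm in independent orthonormal ensembles, each taken from a fixed finite list of ensembles on finite probability spaces. If all influences are $o(1)$, then replacing the variables by independent standard Gaussians changes the joint law (in the weak topology) and each mixed moment by $o(1)$.

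\textbf{(B)} \cite{NP,PT} A homogeneous Gaussian chaos of fixed degree and bounded variance is asymptotically normal if and only if all flattenings of its symmetric tensor have operator norm $o(1)$. Finitely many such chaoses which are separately asymptotically normal are jointly so.

\begin{lemma}\label{lem:fock}
There is an orthogonal decomposition $\mathcal T_k=\bigoplus_\pi\bigotimes_{B\in\pi}\mathcal P_{|B|}$, over the partitions $\pi$ of the positions.

Let $b_1,b_2,\dots$ be orthonormal symmetric primitive tensors, of orders $d_1,d_2,\dots$, and let $G_\alpha=I(b_\alpha)$. Then $G=(G_\alpha)$ converges in law to $\gamma$. The image under $I$ of the symmetrization of $b_{\alpha_1}\otimes\dots\otimes b_{\alpha_N}$ is, up to a constant factor and an error $o(1)$ in $L^2$, the Hermite polynomial in $G$ with leading term $G_{\alpha_1}\cdots G_{\alpha_N}$.
\end{lemma}

\begin{proof}
Unit singular vectors of a flattening whose singular values are bounded away from $0$ are admissible. So $\mathcal P_k$ is the orthogonal complement of all products of two admissible tensors. By induction on $k$, the summands span $\mathcal T_k$.

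Given two different partitions, some block $B$ of one cuts a block of the other. Across $(B,B^c)$, a product of the first kind has rank one, while a product of the second kind has operator norm $o(1)$. This proves orthogonality.

Convergence in law follows from (A) and (B). Contract $b_\alpha$ with a product of primitive tensors. The result is $o(1)$ unless the contraction is empty or matches $b_\alpha$ exactly with one factor, since in all other cases it is bounded by a flattening of a primitive tensor. The product formula for Gaussian chaoses therefore reduces to the Hermite recurrence. The resulting $L^2$ identities concern mixed moments, and transfer to $Z$ by (A).
\end{proof}

A sequence $\varphi$ of functions of $Z$ is \emph{represented} by $\Phi\in L^2(\gamma)$ if $\lim\|\varphi-p(G)\|_2=\|\Phi-p\|_2$ for every polynomial $p$ in finitely many variables. It is \emph{stable} if it is bounded in $L^2$, its homogeneous parts have admissible tensors, and $\lim_{k\to\infty}\lim_n\|\varphi^{>k}\|_2=0$. Lemma~\ref{lem:fock} has the following consequences.

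\dash Every stable sequence is represented, for a suitable family $(b_\alpha)$. The family may be required to contain any given countable orthonormal family of symmetric primitive tensors. Conversely, every $\Phi\in L^2(\gamma)$ represents a stable sequence.

\dash The part of $\Phi$ of Hermite degree $N$ corresponds to the partitions with $N$ blocks.

\dash If $\Phi$ represents $\varphi$, then $(\varphi,G)\to(\Phi(x),x)$ in law. Hence $\psi(\Phi)$ represents $\psi(\varphi)$ whenever $\psi$ is continuous and $\psi(\varphi)^2$ is uniformly integrable.

\subsection*{Revealing a random set}

Choose any coordinate $i=i_n$, write $f=f_i$, and disregard the noise at $i$. Fix $0<\delta\le\frac14$ and let $\theta_1=\theta/(1-2\delta)\le\theta+\delta$. Let $T\sim\delta$. Put $\hat Z_j=1$ on $T$, and let $\hat Z_j$ be the noise of the channel $(\theta_1,t)$ off $T$.

Let $\omega=(\zeta_j,s_j)_j$ be independent extra randomness, where $\zeta_j$ is distributed as $Z_j$, and $s_j$ is a sign equal to $-1$ with probability $\delta$. We realize the noise of the channel $(\theta,t)$ as
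\[
Z_j=\begin{cases}\zeta_j& j\in T,\\ 1& j\notin T,\ \hat Z_j=1,\\ \theta s_j\operatorname{sgn}\hat Z_j&\text{otherwise.}\end{cases}
\]
The output $XZ$ can be generated from $T$, $X\hat Z$ and $\omega$. So, with $\hat f=f(\hat Z)$,
\begin{equation}\label{eq:close}
\|\hat f-f(Z)\|_2^2=\E\hat f^{\,2}-\E f(Z)^2\le\kappa(\delta)^2+o(1).
\end{equation}
Given $T$, the function $\hat f$ does not depend on $Z_T$. Hence $\sum_k(1-(1-\delta)^k)\|f^{=k}\|_2^2\le\kappa(\delta)^2+o(1)$. By double transitivity, each coordinate has influence at most $k/(n-1)$ on $f^{=k}$. Thus $f$ is stable, and is represented by some $U$ with values in $[-1,1]$. We may delete from the $b_\alpha$ all entries involving $i$.

Given $\hat Z$, draw $c\in C$ with probability proportional to $\prod_{j\ne i}(1+c_j\hat Z_j)$. Put
\[
\sigma=c_i,\qquad \eta=(T,\hat Z,c),\qquad Z'=Zc .
\]
The joint law of $(T,\hat Z,c)$ is unchanged by $\hat Z\mapsto\hat Zc$. Since $c_j=1$ wherever $\hat Z_j=1$, the vector $Z'$ is built from $(T,\hat Zc,\omega)$ exactly as $Z$ is built from $(T,\hat Z,\omega)$. In particular $Z'$ is distributed as $Z$. We also have
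\[
f(Z')=\sigma f(Z),\qquad \E[\sigma\mid T,\hat Z,\omega]=\hat f .
\]

Let $g_\alpha$ be the sum of the monomials of $G_\alpha(Z)$ whose coordinates all lie in $T$. It is the same for $Z$ and $Z'$. Pass to the joint limit in law of $G(Z),G(Z'),g,\sigma,\hat f$, together with the conditional means and covariances of $(G(Z),G(Z'),g)$ given $\eta$. Denote the first five limits by $x,x',g,\sigma,\hat U$. In the limit, $\eta$ stands for $\sigma$, $\hat U$, and these means and covariances.

\begin{lemma}\label{lem:joint}
Given $\eta$, the triple $(x,x',g)$ is Gaussian, and the covariance operators of $x$ and of $x'$ are at most the identity. The vector $g$ is independent of $(\eta,x-g,x'-g)$, and its coordinates are independent centered Gaussians of variances $\delta^{d_\alpha}$.
\end{lemma}

\begin{proof}
Write each $\chi_u$ as a sum of three orthogonal pieces: its conditional mean given $(T,\hat Z)$, the remainder on the event that its coordinate is in $T$, and the remainder on the complementary event. Expand $G_\alpha(Z)$, and group the terms by the number of pieces of each kind. Each group is a polynomial in a larger ensemble. Its tensor arises from $b_\alpha$ by applying fixed linear maps at each position and symmetrizing, so it is primitive. One group is the conditional mean of $G_\alpha(Z)$. Call the others \emph{fresh}; $g_\alpha$ is one of them.

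Evaluate finitely many fresh groups at two independent copies of $\omega$, with the same $(T,\hat Z)$. The two vectors are uncorrelated, and by (A) and (B) they are jointly asymptotically normal. So they are asymptotically independent. Consequently the conditional law of the fresh groups given $\eta$ converges in probability to a fixed Gaussian law, and their conditional covariances converge to the unconditional ones. By symmetry the same is true for $Z'$.

Given $\eta$, each fresh group, of $Z$ or of $Z'$, is a homogeneous polynomial in $\omega$. Its conditional influences $\mathrm{Inf}_j$ satisfy $\sum_j\E\,\mathrm{Inf}_j^2\le O(1)\sum_j(\E\,\mathrm{Inf}_j)^2=o(1)$, by hypercontractivity. We may therefore apply (A) and (B) conditionally on $\eta$. They show that the fresh groups of $Z$ and $Z'$ are jointly asymptotically normal given $\eta$.

The conditional covariances of $x$ and $x'$ are deterministic, so they are bounded by the unconditional ones. Finally, $g$ has covariance $\operatorname{diag}(\delta^{d_\alpha})$ and is orthogonal to all other groups of $Z$ and of $Z'$. By the second paragraph the same holds conditionally on $\eta$.
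\end{proof}

In the limit $U(x')=\sigma U(x)$ almost surely. For finitely supported $v$, the laws of $g$ and $g+v$ are equivalent. So Lemma~\ref{lem:joint} gives $U(x'+v)=\sigma U(x+v)$ almost surely. For odd $\phi$ we obtain
\[
\E\phi(U(x+v))=\E\phi(U(x'+v))=\E\,\sigma\phi(U(x+v))=\E\,\hat U\phi(U(x+v)).
\]
By \eqref{eq:close}, $\|\hat U-U(x)\|_2\le\kappa(\delta)$. Letting $\delta\to0$ proves \eqref{eq:translate}. \qed

We record one consequence. Let $\psi_2(s)=\log(1+s)-\sum_\pm\frac{1\pm\theta}2\log(1\pm\theta s)$.

\begin{lemma}\label{lem:score}
Let $\psi$ be $\psi_2$ or $-(1-s)^2$. For finitely supported $v$ we have $\E\psi(U(x+v))\le\E\psi(U(x))$, with equality only if $U(x+v)=U(x)$ almost surely. Moreover $\W_1(\psi(U))=0$.
\end{lemma}

\begin{proof}
In both cases $\psi'(s)=(1-s)w(s)$ with $w$ even and positive. For $\psi_2$ we have $w(s)=\frac1{1-s^2}-\frac{\theta^2}{1-\theta^2s^2}$. So $\frac{1+u}2\psi(s)+\frac{1-u}2\psi(-s)$ has derivative $w(s)(u-s)$ in $s$, and is maximized only at $s=u$.

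Apply \eqref{eq:translate} to the odd part of $\psi$, first truncating $\psi$ from below and then using monotone convergence. It shows that $\E\psi(U(x+v))$ is the mean of the above expression at $u=U(x)$, $s=U(x+v)$. This proves the first claim. Since $\E\psi(U(x+v))=\E\,\psi(U(x))e^{\ip{v,x}-|v|^2/2}$ is maximal at $v=0$, its gradient $\E\,\psi(U(x))x$ at $0$ vanishes.
\end{proof}

\section{Proof of Proposition~\ref{pro:tree}}\label{sec:tree}

Let $F(z)=\log\sum_{c\in C}\prod_j(1+c_jz_j)$. For every $i$,
\begin{equation}\label{eq:F}
F(z)=\log(1+z_if_i(z))+\text{a function independent of }z_i .
\end{equation}
Fix $k\ge2$, and let $F_k$ be the symmetric tensor of the degree $k$ part of $F(Z)$. A \emph{slice} is obtained by fixing the index at one position. By \eqref{eq:F}, the slice of $F_k$ at $(i,a)$ is the tensor of the degree $k-1$ part of $\psi_a(f_i)$. This holds up to a factor depending only on $k$ and a nonzero factor depending only on $a,\theta,t$.

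Let $\mathcal I$ be the Hilbert space of tensors $a$ of order $k$ which are invariant under the group of the code, have $\|a\|^2=O(n)$, and have squared mass $o(n)$ on entries with a repeated coordinate. The squared norm is $\lim\|a\|^2/n$. Slices of such tensors are admissible, by double transitivity. Let $\mathcal I_0$ consist of those $a$ for which $a/\sqrt n$ is primitive.

\begin{lemma}\label{lem:connected}
$F_k\in\mathcal I_0$.
\end{lemma}

\begin{proof}
We first show that every stable $\varphi$ satisfies
\begin{equation}\label{eq:avg}
\frac1n\sum_i\Cov(\varphi,\psi_2(f_i))\to0 .
\end{equation}
Take $T\sim\delta$ independent of $Z$, and let $Z^T$ be $Z$ with the coordinates in $T$ set to $1$. Put $\Delta=F(Z^T)-F(Z)$. By \eqref{eq:F} and the Efron--Stein inequality, $\Var\Delta=O(n)$. Changing the coordinates one at a time gives
\[
\Delta=\sum_{i\in T}\big(\log(1+\tilde f_i)-\log(1+Z_i\tilde f_i)\big),\qquad\tilde f_i=f_i\big(Z^{T\cap[i-1]}\big).
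\]
The average of the $i$-th summand over $Z_i$ is $(1-t)\psi_2(\tilde f_i)$, and all influences of $\varphi$ are $o(1)$. Hence
\[
O(\sqrt n)=\Cov(\varphi,\Delta)=\delta(1-t)\sum_i\Cov(\varphi,\psi_2(\tilde f_i))+o(n).
\]
As in \eqref{eq:close}, $\|\tilde f_i-f_i\|_2\le\kappa(\delta)+o(1)$ uniformly in $i$. Letting $\delta\to0$ and using uniform integrability gives \eqref{eq:avg}.

Suppose that a flattening of $F_k$ has norm $\Omega(\sqrt n)$. Let $y$ be a top unit singular vector on the side not containing the first position. It is symmetric and admissible. Slices have bounded norm, so there is a set $S$ of $\Omega(n)$ coordinates at which some slice has a contraction of norm $\Omega(1)$ with $y$. Expand $y$ in products of orthonormal symmetric primitive tensors $b_\alpha$, $\alpha\in\mathcal A$.

For $\alpha\in\mathcal A$ and rational $r$, let $\varphi$ be represented by $e^{rx_\alpha-r^2/2}$. Given any choice of $i=i_n$, enlarge the family so that it represents $f_i$. By Lemma~\ref{lem:score},
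\[
\lim\Cov(\varphi,\psi_2(f_i))=\E\psi_2(U(x+re_\alpha))-\E\psi_2(U(x))\le0 .
\]
Together with \eqref{eq:avg}, this shows that the covariance is $o(1)$ for all but $o(n)$ coordinates $i$. By a diagonal argument we can choose $i_n\in S$ for which the limit is zero for all $\alpha$ and $r$.

The equality case of Lemma~\ref{lem:score} now says that $U$ does not depend on any $x_\alpha$ with $\alpha\in\mathcal A$. Neither do $\psi_1(U)$ and $\psi_2(U)$. By Lemma~\ref{lem:fock}, the slices at $i_n$ are then orthogonal to every product of $y$ with an admissible tensor. This contradicts $i_n\in S$.
\end{proof}

Let $p$ be a position, and split the remaining positions into nonempty sets $J$ and $J^*$. Let $Q_{p,J}=Q_{p,J^*}$ be the orthogonal projection of $\mathcal I$ onto the closure of the tensors whose slices $a_u$ at position $p$ have bounded rank across $(J,J^*)$.

For a set $K$ of positions, let $\rho_K(a)$ be the Gram matrix of the flattening of $a$ on the side $K$. Given $a$ and $\tau>0$, let $\Pi_u$ be the spectral projection of $\rho_J(a_u)$ for the eigenvalues at least $\tau$. Let $\Pi$ apply $\Pi_u$ to the positions $J$ of the slice at $u$. Then $\Pi a$ truncates the singular value decompositions of the slices. So it lies in $\mathcal I$, its slices have bounded rank, and it is the same if $J^*$ replaces $J$. The slices of $a-\Pi a$ have operator norm at most $\sqrt\tau$, so $\Pi a\to Q_{p,J}a$ as $\tau\to0$.

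In terms of Lemma~\ref{lem:fock}, $Q_{p,J}$ keeps those components of the slices in which $J$ is a union of blocks. In particular, projections with the same $p$ commute.

\begin{lemma}\label{lem:commute}
Each $Q_{p,J}$ preserves $\mathcal I_0$. Let $p\ne p'$, $p'\notin J$ and $p\notin J'$. Then $Q_{p,J}$ and $Q_{p',J'}$ commute on $\mathcal I_0$, and their product on $\mathcal I_0$ is zero if $J\cap J'\neq\emptyset$.
\end{lemma}

\begin{proof}
A tensor $a\in\mathcal I$ lies in $\mathcal I_0$ if and only if $\rho_K(a)=\sum_u\rho_K(a_u)$ has Hilbert--Schmidt norm $o(n)$ for every nonempty $K\not\ni p$. Let $a\in\mathcal I_0$ and $\tilde a=\Pi a$. If $K$ misses $J$ or $J^*$, then $\rho_K(\tilde a)\preceq\rho_K(a)$.

Otherwise write $\tilde a_u=\sum_{r\le m}y_r\otimes y_r^*$, with $y_r^*$ orthonormal on $J^*$ and $m$ bounded. Then $\rho_K(\tilde a_u)\preceq m\sum_r\rho_{K\cap J}(y_r)\otimes\rho_{K\cap J^*}(y_r^*)$, and the second factors have trace $1$. Hence
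\[
\ip{\rho_K(\tilde a_u),\rho_K(\tilde a_{u'})}\le m^2\ip{\rho_{K\cap J}(\tilde a_u),\rho_{K\cap J}(\tilde a_{u'})}.
\]
Summing over $u,u'$ reduces this case to the previous one. So $\tilde a\in\mathcal I_0$, and $Q_{p,J}$ preserves $\mathcal I_0$.

Suppose $J\cap J'=\emptyset$, and let the slices of $a$ at $p$ have bounded rank across $J$. Then $a$ is fixed by the operator on the positions $\{p\}\cup J$ which projects each slice onto the range of $\rho_J(a_u)$. The truncation $\Pi'$ for $(p',J')$ acts on other positions, so $\Pi'a$ is fixed by the same operator. Thus $Q_{p',J'}$ preserves the range of $Q_{p,J}$, and the two projections commute.

Suppose $K=J\cap J'\ne\emptyset$. Take $a,a'\in\mathcal I_0$, with truncations $\Pi$ for $(p,J)$ and $\Pi'$ for $(p',J')$. For unit tensors $y$ on $J$ and $y'$ on $J'$, the product of the projections they define has norm at most $\ip{\rho_K(y),\rho_K(y')}^{1/2}$. Since $\Pi_u\preceq\rho_J(a_u)/\tau$, and likewise for $\Pi'_{u'}$, we get
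\[
\|\Pi_u\Pi'_{u'}\|^2\le O_\tau(1)\,\ip{\rho_K(a_u),\rho_K(a'_{u'})}.
\]
These inner products are nonnegative and sum to $o(n^2)$. By double transitivity, each one for which $u$ and $u'$ have different coordinates is $o(1)$. Slicing at both $p$ and $p'$ now gives $\ip{\Pi a,\Pi'a'}=o(n)$. Let $\tau\to0$.
\end{proof}

We may replace $J$ by $J^*$, so all the projections commute on $\mathcal I_0$. Decompose $F_k$ over their joint eigenspaces. Each nonzero component specifies, for every position $p$, a partition $\pi_p$ of the other positions. By Lemma~\ref{lem:commute} these partitions satisfy
\begin{equation}\label{eq:compatible}
p\ne p',\quad p'\notin J\in\pi_p,\quad p\notin J'\in\pi_{p'}\qquad\Longrightarrow\qquad J\cap J'=\emptyset .
\end{equation}
The next lemma is proved in Section~\ref{sec:remaining}.

\begin{lemma}\label{lem:count}
Partitions $\pi_p$ of $[k]\setminus\{p\}$ which satisfy \eqref{eq:compatible} have $\sum_p|\pi_p|\le2(k-1)$.
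\end{lemma}

Weight the components by their squared norms. As $F_k$ is symmetric, all the $|\pi_p|$ have the same mean, which is therefore at most $2$. The distribution of $|\pi_1|$ is that of the number of blocks in the slices. Summing over $k$, we obtain constants $\lambda_1,\lambda_2>0$ such that
\[
\sum_{a=1,2}\lambda_a\sum_{N\ge1}(N-2)\,\W_N(\psi_a(U))\le0 .
\]
The only negative terms are those with $N=1$, and $\W_1(\psi_2(U))=0$ by Lemma~\ref{lem:score}. So the term $a=2$ can be dropped. \qed

\section{Proof of Proposition~\ref{pro:linear}}\label{sec:linear}

By Proposition~\ref{pro:tree}, $\sum_NN\W_N(\psi_1(U))<\infty$. Since $U$ is a smooth Lipschitz function of $\psi_1(U)$, it lies in the Sobolev space $H^1(\gamma)$. Put $\ell=\E\,U(x)x=\E\nabla U$, so that $\W_1(U)=|\ell|^2$. We may assume $\ell\ne0$. We return to the coupling of Section~\ref{sec:limit}, with $\delta$ fixed.

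\begin{lemma}\label{lem:rigid}
$\Var(\ip{\ell,x'-x}\mid\eta)=0$ almost surely.
\end{lemma}

\begin{proof}
Work conditionally on $\eta$. Let $\xi$ be a centered linear function of $(x,x',g)$, and put $u=\E[x\xi|\eta]$ and $u'=\E[x'\xi|\eta]$. By Lemma~\ref{lem:joint} their norms are at most the conditional standard deviation of $\xi$. The Gaussian derivative in the direction $\xi$ is a closable operator, and for a polynomial $p$ it maps $p(x)$ to $\ip{u,\nabla p(x)}$ and $p(x')$ to $\ip{u',\nabla p(x')}$. Approximate $U$ by polynomials in $H^1(\gamma)$, recalling that $x$ and $x'$ both have law $\gamma$. The identity $U(x')=\sigma U(x)$ then gives
\[
\ip{u',\nabla U(x')}=\sigma\ip{u,\nabla U(x)}.
\]
The choices $\xi=g_\alpha$ show that $\nabla U(x')=\sigma\nabla U(x)$. Now let $\xi$ be the centered version of $\ip{\ell,x'-x}$. We get $\ip{u'-u,\nabla U(x)}=0$.

The vector $(g_1,\dots,g_m)$ has a positive density and is independent of $\eta$, $x-g$ and the other $g_\alpha$. So the last identity persists when $x_1,\dots,x_m$ are replaced by independent standard Gaussians. Average over them and let $m\to\infty$. By reverse martingale convergence the averaged gradient tends to $\ell$ in $L^2$. Thus $0=\ip{u'-u,\ell}=\E[\xi^2|\eta]$.
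\end{proof}

We go back to finite $n$. Fix $0<\varepsilon<1$, and let $e$ be a finitely supported unit vector close to $\ell/|\ell|$. Put
\[
P=\sum_\alpha e_\alpha G_\alpha,\qquad\hat P(\hat Z)=\E[P(Z)\mid T,\hat Z],\qquad D=\hat P(\hat Zc)-\hat P(\hat Z).
\]
Then $\E D^2\le4+o(1)$. For an unrevealed $j$, let $D^j$ be the value of $D$ after negating $\hat Z_j$, with $c$ fixed. Negating $\hat Z_j$ has the same effect on $(Z,Z')$ as negating $s_j$. So the part of $P(Z')-P(Z)$ which is linear in the $s_j$ gives
\[
\delta(1-\delta)\sum_j(D^j-D)^2\le\Var\big(P(Z')-P(Z)\mid\eta\big).
\]
By Lemma~\ref{lem:rigid}, the mean of the right side is at most $4\big|e-\ell/|\ell|\big|^2+o(1)$. Choose $e$ so close to $\ell/|\ell|$ that
\begin{equation}\label{eq:flat}
\E\sum_j(D^j-D)^2\le\varepsilon .
\end{equation}

The symmetry $\hat Z\mapsto\hat Zc$ negates $D$ and multiplies $\hat f$ by $\sigma$. Together with \eqref{eq:close}, it gives
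\begin{equation}\label{eq:signal}
\E\,1_{\sigma=-1}\hat fD=-2\,\E\,1_{\sigma=-1}\hat f\hat P=-\E(1-\hat f)\hat fP(Z)=\ip{e,\ell}+O(\kappa(\delta))+o(1).
\end{equation}
In the last step we used $\E\,U^2x=2\ell$, which is Lemma~\ref{lem:score} for $-(1-s)^2$. Here and in the rest of this section the implied constants are absolute.

We now use all the coordinates at once. Transport $D$ by the group of the code, to get a function $D_i$ for each $i$. Draw $(T,\hat Z)$ on all of $[n]$, and draw $c$ with probability proportional to $\prod_j(1+c_j\hat Z_j)$, the product now including every $j$. Let $B$ be the set of unrevealed coordinates, $z=(\operatorname{sgn}\hat Z_j)_{j\in B}$, and $\mathbf D(z)=(D_i)_{i\in B}$. Write $z^j$ for $z$ with its $j$-th entry negated.

Given $i\in B$ and $z_i$, the new law has density $(1+\theta_1z_i\sigma)/(1+\theta_1z_i\hat f)\le3$ with respect to the earlier coupling at $i$. Hence, by \eqref{eq:flat},
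\begin{equation}\label{eq:bounds}
\E|\mathbf D|^2\le(12+o(1))n,\qquad\E\sum_{j\in B}|\mathbf D(z^j)-\mathbf D(z)|^2\le3\varepsilon n .
\end{equation}
Let $q=(1-t)(1-\delta)\ge\frac38$ be the probability that $i\in B$. Summing over the two values of $z_i$ and using \eqref{eq:signal},
\begin{align}
\frac1n\E\sum_{i:\,c_i=-1}z_iD_i&=-q\theta_1(1-\theta_1^2)\,\E\frac{1_{\sigma=-1}\hat fD}{1-\theta_1^2\hat f^{\,2}}\notag\\
&=-q\theta_1\big(\ip{e,\ell}+O(\kappa(\delta)+\theta_1^2)\big)+o(1).\label{eq:lower}
\end{align}

We bound the same sum in a second way. Let $\beta=\operatorname{artanh}\theta_1$. Given $(T,B,c)$, the law $\mu$ of $z$ is proportional to $e^{-\Lambda(z)}$, where
\[
\Lambda(z)=\log\sum_{c'}e^{\beta\ip{z,c'_B}}-\beta\sum_{j\in B}(1+c_j)z_j
\]
and $c'$ ranges over the codewords equal to $1$ off $B$. This function is convex on $\R^B$, and $\partial_j^2\Lambda\le\beta^2$. It is invariant under $z\mapsto zc_B$, so $\E_\mu z_i=0$ whenever $c_i=-1$. The following lemma is proved in Section~\ref{sec:remaining}.

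\begin{lemma}\label{lem:transport}
Let $\mu\propto e^{-\Lambda}$ on $\{\pm1\}^N$, where $\Lambda$ is smooth and convex on $\R^N$ and $\partial_j^2\Lambda\le\beta^2$ for all $j$. Let $\nu=\varrho\mu$ be a probability measure with $\varrho>0$. Then
\[
|\E_\nu z-\E_\mu z|^2\le4\beta^4N+4\sum_j\E_\nu\Big|\log\frac{\varrho(z^j)}{\varrho(z)}\Big| .
\]
\end{lemma}

Let $y=\mathbf D(z)+\xi$, where $\xi$ is an independent standard Gaussian vector in $\R^B$. Let $\nu$ be the law of $z$ given $(T,B,c,y)$. With $\Delta_j=\mathbf D(z^j)-\mathbf D(z)$, we have $\log(\varrho(z^j)/\varrho(z))=\ip{\xi,\Delta_j}-|\Delta_j|^2/2$. So the lemma and \eqref{eq:bounds} give $\E|\E_\nu z-\E_\mu z|^2\le(4\beta^4+O(\sqrt\varepsilon))n$. By Cauchy--Schwarz,
\[
\Big|\E\sum_{i:\,c_i=-1}z_iD_i\Big|=\Big|\E\sum_{i:\,c_i=-1}(\E_\nu z_i-\E_\mu z_i)\,y_i\Big|\le O(\beta^2+\varepsilon^{1/4})\,n .
\]
Compare this with \eqref{eq:lower}. Letting $\varepsilon\to0$ and $e\to\ell/|\ell|$, and then $\delta\to0$, we obtain $\theta|\ell|=O(\theta^2)$. \qed

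\section{Remaining proofs}\label{sec:remaining}

\subsection*{Proof of Lemma~\ref{lem:cubic}}

We first show that $\W_1(U)+\W_2(U)=O(V^{5/4})$ for small $V$, which determines $v_0$. Recall that $\E U=\E U^2=M$, and that Gaussian polynomials of degree at most $2$ satisfy $\|p\|_4\le3\|p\|_2$.

If $M\ge\frac12$, then $\|1-U\|_{4/3}=O((1-M)^{3/4})$. H\"older's inequality gives $\W_1+\W_2=O(V^{3/2})$.

Let $M\le2^{-8}$. By Lemma~\ref{lem:score} and H\"older's inequality, $\W_1(U)=\W_1(U^2)/4=O(M^{3/2})$. To bound $\W_2$, let $\Gamma$ be a finitely supported positive semidefinite matrix of Hilbert--Schmidt norm $a=M^{1/8}$. Let $v\sim N(0,\Gamma)$, and let $L$ be the density of $x+v$ with respect to $\gamma$. Then $\|L\|_2^2=\det(I-\Gamma^2)^{-1/2}=1+a^2/2+O(a^4)$. The part of $L$ of degree at most $2$ is $1+\frac12(x^{\top}\Gamma x-\operatorname{tr}\Gamma)$, so the rest has norm $O(a^2)$. By \eqref{eq:translate},
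\[
|\E\,UL|=|\E\,U(x)U(x+v)|\le M^{1/2}(\E\,U^2L)^{1/2}=O(M^{3/4}).
\]
Therefore $|\E\,U(x)(x^\top\Gamma x-\operatorname{tr}\Gamma)|=O(M^{3/4}+a^2M^{1/2})=O(aM^{5/8})$. A symmetric matrix is a difference of two positive semidefinite matrices of no larger norm. Hence $\W_2(U)=O(M^{5/4})$.

Now let $V\ge v_0$. Write $U=p+r$, where $p=M+\ip{\ell,x}+(x^\top\Gamma x-\operatorname{tr}\Gamma)$ is the part of degree at most $2$, with $\Gamma$ now symmetric and Hilbert--Schmidt. We may assume $\Var p\ge v_0/2$. For independent $u,w\sim\gamma$, the points $x_\pm=(u\pm w)/\sqrt2$ are independent with law $\gamma$, and
\[
p(x_+)-p(x_-)=\sqrt2\,\ip{\ell+\sqrt2\,\Gamma u,\,w},\qquad\E|\ell+\sqrt2\,\Gamma u|^2=\Var p .
\]
By the Paley--Zygmund inequality, $|\ell+\sqrt2\,\Gamma u|^2\ge v_0/4$ with probability at least $\frac1{12}$. So $|p(x_+)-p(x_-)|\ge3$ with probability at least an absolute constant $c_1>0$. On this event $|r(x_+)-r(x_-)|\ge1$, because $|U|\le1$. Thus $2\W_{\ge3}(U)\ge c_1$. \qed

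\subsection*{Proof of Lemma~\ref{lem:count}}

Call a pair $(p,J)$ with $J\in\pi_p$ \emph{low} if $1\notin J$, and call $p$ the owner of $J$. Exactly $k-1$ pairs are not low. We show that at most $k-1$ pairs are low.

Let $(p,J)$ and $(p',J')$ be low, with $p'\in J$. We claim that $J'\subsetneq J$. If $p\in J'$, then the blocks of $\pi_p$ and $\pi_{p'}$ containing $1$ violate \eqref{eq:compatible}. So $p\notin J'$. By \eqref{eq:compatible}, $J'$ then misses every block of $\pi_p$ other than $J$, and so $J'\subseteq J\setminus\{p'\}$.

If the blocks of two distinct low pairs intersect, then by \eqref{eq:compatible} one of them contains the owner of the other. By the claim, it strictly contains the other block.

Choose an element in each low block $J$ as follows. If no low block lies strictly inside $J$, choose any element. Otherwise choose the owner of a maximal such block $J'$. This element lies in $J$. It lies in no low block strictly inside $J$, since such a block would strictly contain $J'$. Hence the chosen elements are distinct, and none of them is $1$. \qed

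\subsection*{Proof of Lemma~\ref{lem:transport}}

We use the Knothe--Rosenblatt coupling, following the approach of Gozlan, Roberto, Samson and Tetali \cite{GRST} to displacement convexity on the cube. Entropies here are in nats.

Generate $z\sim\nu$ and $z'\sim\mu$ one coordinate at a time. At step $j$, couple the conditional laws $p_j=\nu(\cdot\,|\,z_{<j})$ and $q_j=\mu(\cdot\,|\,z'_{<j})$ optimally. Let $E_j$ be the event $z_j\ne z'_j$, and let $m_j$ be its probability. The chain rule gives
\[
H(\nu)-H(\mu)=\sum_j\E\,\mathrm{KL}(q_j\|p_j)+\sum_j\E\,1_{E_j}\log\frac{p_j(-z_j)}{p_j(z_j)} .
\]
By Pinsker's and Jensen's inequalities, $\E\,\mathrm{KL}(q_j\|p_j)\ge2m_j^2$. Given the first $j$ steps, $z$ has law $\nu(\cdot\,|\,z_{\le j})$. Under this law the mean of $\nu(z^j)/\nu(z)$ is $p_j(-z_j)/p_j(z_j)$. So Jensen's inequality yields
\[
H(\nu)-H(\mu)\ge2\sum_jm_j^2+\sum_j\E\,1_{E_j}\Big(\log\frac{\varrho(z^j)}{\varrho(z)}-\Lambda(z^j)+\Lambda(z)\Big).
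\]
By convexity and the bound on the second derivatives,
\[
\Lambda(z')-\Lambda(z)\ge\sum_j1_{E_j}\big(-2z_j\,\partial_j\Lambda(z)\big)\ge\sum_j1_{E_j}\big(\Lambda(z^j)-\Lambda(z)-2\beta^2\big).
\]
Take expectations and add the two inequalities. The left sides sum to $-\mathrm{KL}(\nu\|\mu)\le0$. Hence
\[
\sum_j(2m_j^2-2\beta^2m_j)\le\sum_j\E_\nu\Big|\log\frac{\varrho(z^j)}{\varrho(z)}\Big| .
\]
It remains to note that $2m_j^2-2\beta^2m_j\ge m_j^2-\beta^4$ and $|\E_\nu z_j-\E_\mu z_j|\le2m_j$. \qed

\begin{thebibliography}{99}

\bibitem{AHO} O.~Abawonse, J.~H\k{a}z{\l}a and R.~O'Donnell, \emph{Generalized Samorodnitsky noisy function inequalities, with applications to error-correcting codes}, arXiv:2508.06940.

\bibitem{AS} E.~Abbe and C.~Sandon, \emph{A proof that Reed--Muller codes achieve Shannon capacity on symmetric channels}, FOCS 2023.

\bibitem{DS} A.~De and R.~Servedio, \emph{Efficient deterministic approximate counting for low-degree polynomial threshold functions}, STOC 2014.

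\bibitem{GNSW} Y.~Geng, C.~Nair, S.~Shamai and Z.~V.~Wang, \emph{On broadcast channels with binary inputs and symmetric outputs}, IEEE Trans. Inform. Theory 59 (2013).

\bibitem{GRST} N.~Gozlan, C.~Roberto, P.-M.~Samson and P.~Tetali, \emph{Displacement convexity of entropy and related inequalities on graphs}, Probab. Theory Related Fields 160 (2014).

\bibitem{HSS} J.~H\k{a}z{\l}a, A.~Samorodnitsky and O.~Sberlo, \emph{On codes decoding a constant fraction of errors on the BSC}, STOC 2021.

\bibitem{HMP} R.~Herry, D.~Malicet and G.~Poly, \emph{Limit distributions for polynomials with independent and identically distributed entries}, arXiv:2412.06749.

\bibitem{J} C.~Jones, \emph{Regularity lemma for Gaussian polynomials}, arXiv:2610.16180.

\bibitem{KM} J.~K\"orner and K.~Marton, \emph{Comparison of two noisy channels}, Topics in Information Theory, North-Holland, 1977.

\bibitem{KH} D.~Kougang-Yombi and J.~H\k{a}z{\l}a, \emph{Weight distribution bounds to relate minimum distance, list decoding, and symmetric channel performance}, arXiv:2604.02994.

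\bibitem{KKMPSU} S.~Kudekar, S.~Kumar, M.~Mondelli, H.~D.~Pfister, E.~\c{S}a\c{s}o\u{g}lu and R.~Urbanke, \emph{Reed--Muller codes achieve capacity on erasure channels}, IEEE Trans. Inform. Theory 63 (2017).

\bibitem{MOO} E.~Mossel, R.~O'Donnell and K.~Oleszkiewicz, \emph{Noise stability of functions with low influences: invariance and optimality}, Ann. of Math. 171 (2010).

\bibitem{N} H.~Nishimori, \emph{Statistical Physics of Spin Glasses and Information Processing}, Oxford University Press, 2001.

\bibitem{NP} D.~Nualart and G.~Peccati, \emph{Central limit theorems for sequences of multiple stochastic integrals}, Ann. Probab. 33 (2005).

\bibitem{PT} G.~Peccati and C.~Tudor, \emph{Gaussian limits for vector-valued multiple stochastic integrals}, S\'eminaire de Probabilit\'es XXXVIII, 2005.

\bibitem{PR} H.~D.~Pfister and G.~Reeves, \emph{From symmetry to capacity: nested codes on binary memoryless symmetric channels}, arXiv:2504.15394.

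\bibitem{RP} G.~Reeves and H.~D.~Pfister, \emph{Reed--Muller codes on BMS channels achieve vanishing bit-error probability for all rates below capacity}, IEEE Trans. Inform. Theory 70 (2024).

\bibitem{S20} A.~Samorodnitsky, \emph{An improved bound on $\ell_q$ norms of noisy functions}, arXiv preprint, 2020.

\bibitem{S22} A.~Samorodnitsky, \emph{On some properties of random and pseudorandom codes}, arXiv preprint, 2022.

\end{thebibliography}

\end{document}
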